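\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\defin}[1]{\emph{\textbf{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\game}{\mathbb{G}}
\newcommand{\gua}{\mathrm{gua}}
\newcommand{\dfn}{\mathrm{def}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Imperfect Information Stochastic Games Without a Maxmin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finite zero-sum stochastic games with signals and ask whether the uniform maxmin always exists. We show that it does not. In a game with eight states and no signals, the first player cannot guarantee more than $0$ and the second player cannot defend less than $1$. We then show that the maxmin may fail to exist even if all information is public and the $n$-stage and discounted values converge uniformly in the initial distribution. In that game the first player cannot guarantee the limit of the values. Hence Mertens' conjecture on the more informed player remains false when one assumes away the oscillations used by Ziliotto to refute it. Both proofs rely on a probabilistic automaton that lets a player take arbitrarily small risks, but only after an exponentially long preparation.
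\end{abstract}

\section{Introduction}

Stochastic games with signals are the general finite model of a repeated conflict under imperfect information~\cite{Mer87,MSZ15}. At each stage two players, Eve and Adam, choose actions. A hidden state is then updated at random and each player receives a signal. Eve wants the average payoff to be high and Adam wants it to be low.

There are two classical ways to study long games. The first is to look at the limit of the value $v_n$ of the game with $n$ stages, in which both players know $n$. The second is to ask for strategies that work for all large $n$ at once. Eve \emph{guarantees} an amount if she can secure it, up to any $\epsilon$, with a single strategy in all long games. Adam \emph{defends} an amount if he can answer each strategy of Eve with a single strategy that holds her to it, up to any $\epsilon$, in all long games. The \emph{maxmin} is an amount that Eve guarantees and Adam defends. The minmax is defined symmetrically.

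The maxmin and the minmax often differ, and proving that each of them exists has been a recurring goal of the theory~\cite{MSZ15}. This was achieved for repeated games with incomplete information~\cite{AM95,MSZ15}, for variants of the Big Match with one informed player~\cite{Sor84}, and for games with a single player~\cite{RSV02}. When the state is observed, it was achieved first with observed actions~\cite{MN81} and then with arbitrary signals on the actions~\cite{Cou03,RSV03}. To our knowledge, the general case has remained open.

Mertens~\cite{Mer87} conjectured that $v_n$ always converges, and that Eve guarantees the limit whenever she is more informed than Adam. Ziliotto~\cite{Zil16a} refuted both statements with a game with public signals whose values do not converge. This leaves the substance of the second statement untouched: if the values do converge, can a more informed Eve guarantee their limit? Convergence from one initial state is too weak a hypothesis, since the $n$-stage and discounted values may then have different limits~\cite{Zil16b}. The natural hypothesis is uniform convergence over all initial distributions. Convergence and the guarantee have been established together for recursive games~\cite{LV16}, for absorbing games with incomplete information on one side~\cite{Zil24}, and for ergodic blind games~\cite{CLSZ}.

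Our starting point is an idea of Carayol, L\"oding and Serre~\cite{CLS}. To prove that positive winning in safety games is undecidable for pure strategies, they let a blind Eve play the Hide-or-Run game of~\cite{dAHK07} through a probabilistic automaton. Each word that she feeds to the automaton makes her run some risk, and she wins exactly when these risks can be made summable. For a safety objective, the length of the words does not matter. With average payoffs it does. We use an automaton for which a risk of $1/m$ requires about $2^m$ stages. Eve can then afford to use it at very sparse dates. She cannot afford to use it at every time scale, because the harmonic series diverges.

We obtain two results. In Section~\ref{sec:blind} we give a game with eight states that has no maxmin, with the largest possible gap between what Eve guarantees and what Adam defends (Theorem~\ref{thm:blind}). In Sections~\ref{sec:public} and~\ref{sec:bound} we give a game with public signals whose values converge uniformly to a limit close to $1$. Adam cannot defend less than this limit, and yet Eve can guarantee almost nothing (Theorem~\ref{thm:public}). A variant has neither a maxmin nor a minmax.

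The closest constructions are the games with oscillating values of Ziliotto~\cite{Zil16a}, Vigeral~\cite{Vig13}, and Renault and Ziliotto~\cite{RZ20}. Our second game borrows from them a trade-off between time and risk that is available only at widely spaced scales. We add a costly way to change scales, which removes the oscillations without making the limit attainable. A race between two rare events, as in our automaton, goes back to Freivalds~\cite{Fre81} and is central in~\cite{GO10}. The adjustment of a discount factor to past payoffs in Section~\ref{sec:defend} follows Mertens and Neyman~\cite{MN81}. With infinitely many states, uniform convergence was already known not to yield a uniform guarantee~\cite{MS93}, and the point here is that the game is finite. Finally, the examples of~\cite{GRSVZ16} concern a different question, namely whether games with a limsup payoff have a value.

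Table~\ref{tab:summary} places our results among the known ones.

\section{Definitions}

A \defin{game} consists of a finite set $S$ of states, finite sets of actions and of signals for each player, a payoff function $g:S\to[0,1]$, and a transition function. The latter maps a state and a pair of actions to a probability distribution over triples made of a state and one signal per player.

The first state $X_1$ is drawn from an initial distribution $\mu$. At stage $t$ the payoff is $g(X_t)$, the players choose their actions simultaneously, and the transition function produces $X_{t+1}$ and the signals. A \defin{strategy} maps the past actions and signals of its owner to a distribution over actions. For strategies $\phi$ of Eve and $\psi$ of Adam, we let
\[
\gamma_n(\phi,\psi)=\E\Big[\frac1n\sum_{t=1}^n g(X_t)\Big],
\qquad
\gamma_\lambda(\phi,\psi)=\E\Big[\sum_{t\ge1}\lambda(1-\lambda)^{t-1}g(X_t)\Big].
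\]
The zero-sum games with these payoffs have values, written $v_n(\mu)$ and $v_\lambda(\mu)$~\cite{MSZ15}. Limits are always taken as $n\to\infty$ and $\lambda\to0$.

Eve \defin{guarantees} $w$ if for every $\epsilon>0$ there are $\phi$ and $N$ such that $\gamma_n(\phi,\psi)\ge w-\epsilon$ for all $\psi$ and all $n\ge N$. Adam \defin{defends} $w$ if for every $\epsilon>0$ and every $\phi$ there are $\psi$ and $N$ such that $\gamma_n(\phi,\psi)\le w+\epsilon$ for all $n\ge N$. The largest amount that Eve guarantees and the least amount that Adam defends are respectively
\[
\gua=\sup_\phi\,\liminf_n\,\inf_\psi\gamma_n(\phi,\psi)
\qquad\text{and}\qquad
\dfn=\sup_\phi\,\inf_\psi\,\limsup_n\gamma_n(\phi,\psi).
\]
Clearly $\gua\le\dfn$. The \defin{maxmin} exists if $\gua=\dfn$. The \defin{minmax} is obtained by exchanging the roles of the players. The game has a \defin{uniform value} if both exist and coincide.

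Eve is \defin{more informed} than Adam if her signal determines his signal and his action. A game has \defin{public signals} if both players receive the same signal and it reveals both actions. Each player is then more informed than the other.

\begin{remark}\label{rk:shapley}
With public signals, the players share the conditional distribution $\mu'$ of $X_2$ after the first stage. The values satisfy the Shapley equations~\cite{MSZ15}
\[
v_n(\mu)=\mathrm{val}\ \E\big[\tfrac1n g(X_1)+\tfrac{n-1}n v_{n-1}(\mu')\big],
\qquad
v_\lambda(\mu)=\mathrm{val}\ \E\big[\lambda g(X_1)+(1-\lambda)v_\lambda(\mu')\big],
\]
where $\mathrm{val}$ is the value of the matrix game indexed by the first pair of actions.
\end{remark}

A \defin{lottery} is a finite Markov chain with an initial distribution, in which some states are marked \emph{success} and some others \emph{failure}. A \defin{draw of length $m$} starts the chain afresh, runs it for $m$ steps and reads the mark, if there is one. In our games a lottery is a hidden part of the state. A player uses one stage per step and one more to read the mark, so the draw lasts $m+1$ stages. No signal depends on the lottery before it is read. Hence, conditionally on the earlier actions and outcomes, the probabilities of success and failure depend only on $m$.

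\section{A Blind Game Without a Maxmin}\label{sec:blind}

\subsection{A Slow Lottery}

The \defin{slow lottery} tosses a fair coin at each step and counts the heads, up to $2$. It starts in state $0$. State $0$ is marked failure, state $1$ is marked success, and state $2$ is unmarked. A draw of length $m$ therefore succeeds with probability $m2^{-m}$ and fails with probability $2^{-m}$.

\begin{lemma}\label{lem:slow}
The slow lottery has the following properties.
\begin{enumerate}
\item If draws of length $m$ are repeated until one succeeds or fails, this takes $2^m$ stages on average and ends in failure with probability $1/(m+1)$.
\item Suppose that at most $T$ draws are made, where the lengths and the decision to make each draw may depend on the past. Let $W$ and $D$ be the expected numbers of successes and failures. Then $W\le MD+TM2^{-M}$ for every integer $M\ge1$.
\end{enumerate}
\end{lemma}

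\begin{proof}
A draw of length $m$ lasts $m+1$ stages and is marked with probability $(m+1)2^{-m}$. This gives the first item. For the second, a draw of length at most $M$ is at most $M$ times as likely to succeed as to fail. A longer draw succeeds with probability at most $M2^{-M}$. It remains to sum over the draws.
\end{proof}

\subsection{Hide-or-Run with Average Payoffs}

We now define the game $\game_0$. Its states are the pairs in $\{0,1,2\}\times\{\mathit{hiding},\mathit{running}\}$, together with two absorbing states $\top$ and $\bot$. The first component is the state of the slow lottery. The payoff is $1$ in $\top$ and while Adam is hiding, and it is $0$ elsewhere. The game starts in $(0,\mathit{hiding})$, and the players receive no information.

Adam has two actions. One does nothing, and the other sets the second component to $\mathit{running}$. His action is applied first. Eve also has two actions. Action $a$ performs one step of the lottery. Action $b$ reads the lottery and resets it to $0$, with the following effect.
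\begin{itemize}
\item A failure leads to $\bot$.
\item A success leads to $\top$ if Adam is running, and has no effect if he is hiding.
\end{itemize}
So Adam may start running once, unnoticed, and Eve earns nothing until she catches him. Every attempt to catch him puts her at risk.

\begin{theorem}\label{thm:blind}
In $\game_0$ one has $\lim v_n=\lim v_\lambda=1$, $\dfn=1$ and $\gua=0$. In particular, $\game_0$ has no maxmin.
\end{theorem}

\begin{proof}
As Eve receives no information, we can generate all her actions and all the coin tosses in advance, independently of Adam. This defines the outcome of each of her draws, including those made after absorption.

For $m\ge1$ let $r=\lceil 2^m/\sqrt m\rceil$, and call the word $(a^mb)^{r+1}$ a \emph{volley of order $m$}. A volley \emph{misfires} if it contains a failure or contains no success. Its first draw has length at least $m$ and the others have length $m$. Hence it misfires with probability at most
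\[
(r+1)2^{-m}+(1-m2^{-m})^r\ \le\ \frac2{\sqrt m}+e^{-\sqrt m}\ \le\ \frac3{\sqrt m}.
\]

\emph{The values.} Fix $K$ and $m$. If $n$ is large or $\lambda$ is small, the stages can be split into $K$ consecutive periods, each longer than a volley of order $m$ and each of weight at most $2/K$ in the payoff. Eve plays a volley at the start of each period, and plays $a$ otherwise. If no volley misfires, the stages with payoff $0$ lie within two consecutive periods. So the value is at least $1-4/K-3K/\sqrt m$, which can be made arbitrarily close to $1$.

\emph{Adam defends nothing below $1$.} Let $\phi$ play volleys of orders $m_1,m_2,\ldots$ one after the other, where $\sum_i3/\sqrt{m_i}\le\epsilon$. Assume that none misfires. Either Adam never runs, or he is caught by the end of the first volley that starts after he does. In both cases the payoff is eventually $1$ forever. By Fatou's lemma, $\liminf_n\gamma_n(\phi,\psi)\ge1-\epsilon$ for every $\psi$.

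\emph{Eve guarantees nothing above $0$.} Fix a strategy $\phi$ and an integer $K\ge2$. Let $I_k$ be the set of stages $t$ with $K^k\le t<K^{k+1}$. Let $D_k$ be the probability that the first failure occurs in $I_k$. Let $W_k$ be the expected number of successes that occur in $I_k$ before the first failure. Lemma~\ref{lem:slow} with $M_k=\lceil2(k+1)\log_2K\rceil$ gives
\[
W_k\le M_kD_k+M_kK^{-(k+1)}.
\]
Since $\sum_kD_k\le1$ and $\sum_k1/k=\infty$, we have $\liminf_kkD_k=0$. Therefore $\liminf_kW_k=0$.

Let $\psi_k$ start running at stage $K^k$. From the next stage up to stage $K^{k+1}$ the payoff is $0$, unless one of the successes counted by $W_k$ occurs. Hence $\gamma_{K^{k+1}}(\phi,\psi_k)\le1/K+W_k$, and so $\liminf_n\inf_\psi\gamma_n(\phi,\psi)\le1/K$. This holds for every $K$.
\end{proof}

\section{Games with Public Signals}\label{sec:public}

In $\game_0$ Eve does not see the actions of Adam. If she did, she could wait until he runs and then play a single volley. We now remove this asymmetry.

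\begin{theorem}\label{thm:public}
For every $\epsilon>0$ there is a game with public signals, in which the players observe the payoffs and move in turn, with the following properties.
\begin{enumerate}
\item The functions $v_n$ and $v_\lambda$ converge to the same limit, uniformly over all initial distributions.
\item For some initial distribution, this limit is a number $c\ge1-\epsilon$, and one has $\dfn=c$ and $\gua\le\epsilon$.
\end{enumerate}
\end{theorem}

This section defines the game, proves the first item and computes $\dfn$. Section~\ref{sec:bound} bounds $\gua$.

\subsection{The Game}

Fix a power of two $q\ge16$, and let $Q=q^2$ and $c=1-1/q$.

The \defin{quick lottery} has three states, marked success, marked failure and unmarked. It starts in each marked state with probability $1/2$. At each step it stays in the success state with probability $1/Q$, it stays in the failure state with probability $1/Q^2$, and otherwise it moves to the unmarked state forever. A draw of length $m$ succeeds and fails with respective probabilities
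\[
s(m)=\tfrac12Q^{-m}\qquad\text{and}\qquad f(m)=\tfrac12Q^{-2m}.
\]

A state of the game $\game_q$ consists of a \defin{mode}, a state of each of the two lotteries, and a counter modulo $q$. The modes are the following.
\begin{itemize}
\item For each $i\in\mathbb Z/q\mathbb Z$ there is a good mode $G_i$. Its payoff is $1$ and only Adam's action matters there.
\item For each such $i$ there is a bad mode $B_i$. Its payoff is $0$ and only Eve's action matters there.
\item There are three absorbing modes $\top$, $\bot$ and $\diamond$, with payoffs $1$, $0$ and $c$.
\end{itemize}
We call $i$ the \defin{position}. The public signal consists of the two actions and the new mode.

Both players have an action $\mathit{step}$, which advances both lotteries and increments the counter. Every other action has the effect listed below, and then restarts both lotteries and sets the counter to $0$. The mode changes only where stated.
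\begin{itemize}
\item The action $\mathit{reset}$, available to both players, has no further effect.
\item Adam's action $\mathit{quit}$ leads to $\diamond$.
\item Adam's action $\mathit{read}$ in $G_i$ reads the quick lottery. A failure leads to $\top$. A success leads to $B_i$ with probability $1/q$, and we call this move a \defin{knock}.
\item Eve's action $\mathit{read}$ in $B_i$ has no effect unless the counter equals $i$. In that case it reads the quick lottery. A failure leads to $\bot$. A success leads to $G_i$, and we call this move a \defin{recovery}.
\item Eve's action $\mathit{switch}$ in $B_i$ reads the slow lottery. A failure leads to $\bot$. A success leads to $B_{i+1}$, and we call this move a \defin{shift}.
\end{itemize}
The distinguished initial distribution has mode $G_0$, freshly started lotteries and counter $0$.

The idea is as follows. With draws of the same length, a recovery costs Eve $q$ times less than a knock costs Adam, both in time and in risk. The best length depends on the horizon, and Eve needs the matching position to use it. For a known horizon she needs only a bounded number of shifts, whose cost tends to $0$. For an unknown horizon she has to keep shifting.

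\subsection{Playing at a Fixed Scale}

Let $U$ be the function on states that equals the payoff in the absorbing modes and equals $c$ in the others. Let $h=g-U$. Thus $h$ equals $1/q$ in the good modes, $-c$ in the bad modes and $0$ in the absorbing ones.

\begin{lemma}\label{lem:scale}
There are strategies $\phi_\lambda$ of Eve and numbers $\eta(\lambda)\ge0$, for $0<\lambda\le1$, such that $\eta(\lambda)\to0$ and the following holds. For every initial distribution supported on a single mode, every strategy of Adam and every $T\ge0$, the strategy $\phi_\lambda$ ensures
\[
\E\Big[U(X_{T+1})+\lambda\sum_{t=1}^Th(X_t)\Big]\ \ge\ U(X_1)-\eta(\lambda).
\]
\end{lemma}

\begin{proof}
We may assume that the initial mode is not absorbing. Let
\[
A=\min_{k\ge0}\frac{\lambda(k+1)+f(k)}{s(k)}=\min_{k\ge0}\big(2\lambda(k+1)Q^k+Q^{-k}\big),
\]
and let $j$ attain this minimum. Then $A\to0$ as $\lambda\to0$, and $\lambda(j+1)\le A$. Let $m=\lfloor\frac12\log_2(1/\lambda)\rfloor$.

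The strategy $\phi_\lambda$ begins with $\mathit{reset}$ if the initial mode is bad. Afterwards, in mode $B_i$, it makes slow draws of length $m$ if $i\not\equiv j\pmod q$, and quick draws of length $j$ otherwise.

Consider the first $T$ stages. Let $t_G$ and $t_B$ be the expected numbers of those spent in good and in bad modes. Let $e$ and $d$ be the probabilities that $X_{T+1}$ has mode $\top$ and $\bot$. Let $K$ be the expected number of knocks.

Every draw of Adam, except possibly the first, starts with a fresh lottery within these stages. Such a draw of length $k$ contributes $\lambda(k+1)+f(k)\ge As(k)$ to $\lambda t_G+e$, and it yields a knock with probability $s(k)/q$. Hence
\[
K\le1+\frac{\lambda t_G+e}{qA}.
\]

We now bound $\lambda t_B+d$. Eve needs fewer than $q$ shifts, so by Lemma~\ref{lem:slow} her slow draws contribute at most $q\big(\lambda2^m+\frac1{m+1}\big)$. Each completed quick draw contributes $\lambda(j+1)+f(j)=As(j)$. Together these draws contribute $A$ times the expected number of recoveries, which is at most $K+1$. The initial reset and an unfinished quick draw add at most $\lambda(j+1)\le A$. Therefore
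\[
\lambda t_B+d\ \le\ \frac{\lambda t_G+e}q+\eta(\lambda),
\qquad\text{where}\quad
\eta(\lambda)=3A+q\Big(\lambda2^m+\frac1{m+1}\Big),
\]
and $\eta(\lambda)$ tends to $0$. Finally, the expectation in the statement is equal to $c+(\lambda t_G+e)/q-c(\lambda t_B+d)$, and $U(X_1)=c\le1$.
\end{proof}

As the mode is public, Eve may start playing $\phi_\lambda$ after any history. The lemma then holds conditionally on that history.

\subsection{Convergence of the Values}

\begin{proposition}\label{prop:conv}
In $\game_q$, the functions $v_n$ and $v_\lambda$ converge uniformly to the same limit. For a distribution supported on a single mode, the limit is the value of $U$ on that mode.
\end{proposition}

\begin{proof}
First let $\mu$ be supported on a single mode, and let $u$ be the value of $U$ on it. All the estimates below are uniform in $\mu$.

If Adam quits at his first opportunity, the payoff exceeds $u$ during at most one stage. Hence $v_n(\mu)\le u+1/n$ and $v_\lambda(\mu)\le u+\lambda$.

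For the discounted game, average the inequality of Lemma~\ref{lem:scale} over $T\ge0$ with the weights $\lambda(1-\lambda)^T$. This gives
\[
\E\sum_{t\ge1}\lambda(1-\lambda)^{t-1}\big(U(X_t)+(1-\lambda)h(X_t)\big)\ \ge\ u-\eta(\lambda).
\]
As $g=U+h$ and $|h|\le1$, we get $v_\lambda(\mu)\ge u-\eta(\lambda)-\lambda$.

For the $n$-stage game, fix $K$ and split the stages into $K$ periods whose lengths $T_1,\ldots,T_K$ differ by at most one. Let $r_k=T_k+\cdots+T_K$ and $r_{K+1}=0$. In period $k$ Eve plays $\phi_{1/r_k}$. Let $u_k$ be the expectation of $U$ at the first stage of period $k$, and let $u_{K+1}=\E\,U(X_{n+1})$. Let $p_k$ be the probability that absorption takes place during period $k$. Summing over the stages of that period, we have
\[
\sum_t\E\,h(X_t)\ge r_k\big(u_k-u_{k+1}-\eta(1/r_k)\big)
\qquad\text{and}\qquad
\sum_t\E\,U(X_t)\ge T_k(u_{k+1}-p_k).
\]
The first inequality is Lemma~\ref{lem:scale}, and the second holds because $U$ changes only at absorption. So the expected total payoff of the period is at least
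\[
r_ku_k-r_{k+1}u_{k+1}-r_k\eta(1/r_k)-T_kp_k.
\]
We sum over $k$ and use $\sum_kp_k\le1$ to obtain
\[
v_n(\mu)\ \ge\ u-\sum_{k=1}^K\eta(1/r_k)-\frac{\lceil n/K\rceil}n.
\]
Every $r_k$ is at least $\lfloor n/K\rfloor$, so the right-hand side tends to $u-1/K$. Since $K$ is arbitrary, $v_n(\mu)\to u$.

Now let $\mu$ be arbitrary. After one stage, the conditional distribution $\mu'$ is supported on a single mode. The value of a matrix game is $1$-Lipschitz in its entries. By Remark~\ref{rk:shapley}, both $v_n(\mu)$ and $v_\lambda(\mu)$ converge uniformly to $\mathrm{val}\ \E\,U(X_2)$.
\end{proof}

\subsection{What Adam Can Defend}\label{sec:defend}

From now on the game starts from the distinguished initial distribution.

\begin{proposition}\label{prop:def}
In $\game_q$ one has $\dfn=c$.
\end{proposition}

\begin{proof}
Adam defends $c$ by quitting. For the converse, fix $\kappa\in(0,1/2)$. Split the stages into consecutive periods $J_1,J_2,\ldots$ of lengths $T_1,T_2,\ldots$, chosen so large that
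\[
T_\ell\ge\max\big(2^\ell,\ \ell(T_1+\cdots+T_{\ell-1})\big)
\qquad\text{and}\qquad
\eta(\lambda)\le\kappa2^{-\ell}\ \text{ for all }\lambda\le2^\ell/T_\ell.
\]
Eve maintains a budget $Z_\ell$, starting with $Z_1=\kappa$. In period $\ell$ she plays $\phi_{\lambda_\ell}$ with $\lambda_\ell=\kappa Z_\ell/T_\ell$. At the end of the period she sets
\[
S_\ell=\frac1{T_\ell}\sum_{t\in J_\ell}h(X_t)
\qquad\text{and}\qquad
Z_{\ell+1}=Z_\ell(1-\kappa S_\ell).
\]
She can compute these quantities because she sees the modes. As $|S_\ell|\le1$, we have $0<Z_\ell\le2^\ell$. Call this strategy $\phi$, and fix any strategy $\psi$ of Adam.

Let $U_\ell$ be the value of $U$ at the first stage of $J_\ell$. Note that $\lambda_\ell\sum_{t\in J_\ell}h(X_t)=Z_\ell-Z_{\ell+1}$. So Lemma~\ref{lem:scale} gives
\[
\E[U_{\ell+1}-Z_{\ell+1}]\ge\E[U_\ell-Z_\ell]-\kappa2^{-\ell}.
\]
Hence $\E[U_\ell-Z_\ell]\ge c-2\kappa$ for all $\ell$. In particular $\E\,U_\ell\ge c-2\kappa$ and $\E\,Z_\ell\le2$.

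We have $\ln(1-x)\ge-x-x^2$ for $|x|\le1/2$. Together with Jensen's inequality, this yields for every $L$
\[
\ln2\ \ge\ \E\ln Z_{L+1}\ \ge\ \ln\kappa-\kappa\sum_{\ell=1}^L\E\,S_\ell-L\kappa^2.
\]
It follows that $\limsup_\ell\E\,S_\ell\ge-\kappa$.

Let $p_\ell$ be the probability that absorption takes place during $J_\ell$. It tends to $0$, since $\sum_\ell p_\ell\le1$. The expected average payoff over $J_\ell$ is at least $\E\,S_\ell+\E\,U_\ell-p_\ell$. The earlier periods make up a fraction at most $1/\ell$ of the stages played by the end of $J_\ell$. Therefore $\limsup_n\gamma_n(\phi,\psi)\ge c-3\kappa$. This holds for every $\psi$, and $\kappa$ is arbitrary.
\end{proof}

\section{Upper Bound on What Eve Can Guarantee}\label{sec:bound}

We let Adam use longer and longer draws, and stay idle whenever the position matches their length. To keep her average payoff up, Eve must then either shift or recover with draws shorter than his. In the $\ell$-th epoch, either choice costs her a risk of order $1/\ell$, and this risk is much larger than Adam's.

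\begin{proposition}\label{prop:gua}
In $\game_q$ one has $\gua\le13/q$.
\end{proposition}

\begin{proof}
Assume toward a contradiction that there are $\phi$ and $N$ such that $\gamma_n(\phi,\psi)\ge13/q$ for all $\psi$ and all $n\ge N$.

Split the stages into consecutive \emph{epochs} $I_1,I_2,\ldots$ with $|I_\ell|=Q^{2\ell-1}$, and let $n_\ell$ be the last stage of $I_\ell$. Let
\[
R_\ell=\frac{|I_\ell|\,f(\ell)}{\ell+1}=\frac1{2Q(\ell+1)}
\qquad\text{and}\qquad
M_\ell=3\ell\log_2Q.
\]
We have $n_{\ell-1}/n_\ell\le1/Q^2$. So we can choose $\ell_0\ge q$ such that all $\ell\ge\ell_0$ satisfy
\[
n_\ell\ge N,\qquad
3Q^{1-\ell}\le R_\ell,\qquad
M_\ell Q^{-\ell-1}\le\frac1q,\qquad
\frac{n_{\ell-1}}{n_\ell}+\frac{\ell}{|I_\ell|}\le\frac1q.
\]

The strategy $\psi$ of Adam plays $\mathit{reset}$ before epoch $\ell_0$. In an epoch $\ell\ge\ell_0$ and in mode $G_i$, it makes a draw of length $\ell$ whenever $i\not\equiv\ell\pmod q$ and at least $\ell+1$ stages remain in the epoch. Otherwise it plays $\mathit{reset}$. It never quits.

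For the play induced by $\phi$ and $\psi$, and for $\ell\ge\ell_0$, we use the following notation.
\begin{itemize}
\item $x_\ell$ is the expected fraction of $I_\ell$ taken up by Adam's draws.
\item $y_\ell$ is the probability that the mode $G_i$ with $i\equiv\ell$ occurs in $I_\ell$.
\item $W_\ell$ is the expected number of shifts in $I_\ell$.
\item $e_\ell$ and $d_\ell$ are the probabilities of moving to $\top$ and to $\bot$ during $I_\ell$.
\end{itemize}
Adam makes $x_\ell|I_\ell|/(\ell+1)$ draws on average in $I_\ell$. Hence $e_\ell=x_\ell R_\ell$, and the expected number of knocks is $x_\ell R_\ell Q^\ell/q$.

\smallskip
\emph{The cost of recoveries.} Within the epoch, the number of knocks exceeds the number of recoveries by at most one. We sort the recoveries by the length $j$ of the draw that produces them.
\begin{itemize}
\item If $j<\ell$, then $s(j)\le Q^{\ell-1}f(j)$. So there are at most $Q^{\ell-1}d_\ell$ such recoveries on average.
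\item If $j>\ell$, then $s(j)\le s(\ell)/Q$, and at most $|I_\ell|/(\ell+1)+1$ such draws end in the epoch. So there are at most $Q^{\ell-1}R_\ell+1$ such recoveries on average.
\item If $j=\ell$, then the position is congruent to $\ell$, and Adam stays idle for the rest of the epoch. So there is at most one such recovery.
\end{itemize}
Thus $x_\ell R_\ell Q^\ell/q\le Q^{\ell-1}(d_\ell+R_\ell)+3$. Multiplying by $Q^{1-\ell}$, we get
\begin{equation}\label{eq:rec}
q\,x_\ell R_\ell\ \le\ d_\ell+2R_\ell.
\end{equation}

\emph{The cost of shifts.} Lemma~\ref{lem:slow} gives $W_\ell\le M_\ell d_\ell+M_\ell Q^{-\ell-1}$. Since $q\ge16$, we have $M_\ell R_\ell\le3(\log_2q)/Q\le1/q$. Therefore
\begin{equation}\label{eq:shift}
q\,W_\ell\ \le\ d_\ell/R_\ell+1.
\end{equation}

\emph{The payoff.} A stage of $I_\ell$ has a positive payoff only in one of four cases: the mode is $\top$, Adam is making a draw, the mode is $G_i$ with $i\equiv\ell$, or the stage is one of the last $\ell$ of the epoch. By the choice of $\ell_0$,
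\begin{equation}\label{eq:pay}
\frac{13}q\ \le\ \gamma_{n_\ell}(\phi,\psi)\ \le\ \frac1q+\sum_{k=\ell_0}^{\ell}e_k+x_\ell+y_\ell.
\end{equation}

\emph{Summing over blocks.} Group the epochs from $\ell_0$ on into \emph{blocks} of $q$ consecutive ones. For a block $J$, write $R_J$, $e_J$ and $d_J$ for the sums of $R_\ell$, $e_\ell$ and $d_\ell$ over $J$. We prove by induction on the blocks that
\begin{equation}\label{eq:ind}
d_J\ge R_J/2\qquad\text{and}\qquad q\,e_J\le5d_J.
\end{equation}

Assume that this holds for the blocks before $J$. As $\sum_\ell d_\ell\le1$, the probability of moving to $\top$ during those blocks is at most $5/q$. Moreover $e_J\le R_J\le1/q$. So for every $\ell\in J$, the sum of the $e_k$ in~\eqref{eq:pay} is at most $6/q$. Summing~\eqref{eq:pay} over $J$ gives
\[
\sum_{\ell\in J}(x_\ell+y_\ell)\ge6.
\]

Let $D=\sum_{\ell\in J}d_\ell/R_\ell$. By~\eqref{eq:rec} we have $\sum_{\ell\in J}x_\ell\le D/q+2$. The indices in $J$ are distinct modulo $q$, and the position changes only through shifts. So the number of epochs $\ell\in J$ in which the position is at some stage congruent to $\ell$ is at most one more than the number of shifts in the block. With~\eqref{eq:shift}, this gives
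\[
\sum_{\ell\in J}y_\ell\ \le\ 1+\sum_{\ell\in J}W_\ell\ \le\ D/q+2.
\]
Hence $6\le2D/q+4$, that is, $D\ge q$.

Since $\ell_0\ge q$, the numbers $R_\ell$ with $\ell\in J$ are within a factor $2$ of each other. So each of them is at least $R_J/(2q)$, and $d_J\ge D\,R_J/(2q)\ge R_J/2$. Summing~\eqref{eq:rec} over $J$ now gives $q\,e_J\le d_J+2R_J\le5d_J$. This establishes~\eqref{eq:ind}.

It follows that $1\ge\sum_{\ell\ge\ell_0}d_\ell\ge\frac12\sum_{\ell\ge\ell_0}R_\ell$. This is a contradiction, because the last series diverges.
\end{proof}

Theorem~\ref{thm:public} follows from Propositions~\ref{prop:conv}, \ref{prop:def} and~\ref{prop:gua}, by taking $q\ge13/\epsilon$. The construction can also be made symmetric.

\begin{corollary}\label{cor:both}
There is a game with public signals whose values converge uniformly and which has neither a maxmin nor a minmax.
\end{corollary}

\begin{proof}
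Let $\game_q'$ be obtained from $\game_q$ by exchanging the players and replacing $g$ by $1-g$. In $\game_q'$ the values tend to $1/q$, and Eve guarantees this amount by quitting. Add an initial state in which a fair public coin decides which of the two games is played. Uniform convergence follows as at the end of the proof of Proposition~\ref{prop:conv}.

After the toss, strategies are chosen separately in the two games. By Proposition~\ref{prop:gua} we get $\gua\le\frac12(13/q+1/q)<\frac12$. Eve can quit in $\game_q'$ and use the strategies of Proposition~\ref{prop:def} in $\game_q$, so $\dfn\ge\frac12(c+1/q)=\frac12$. Hence there is no maxmin. By symmetry there is no minmax.
\end{proof}

\section{Summary}

We studied finite zero-sum stochastic games with signals, in which the payoff is averaged over a long and unknown number of stages. We showed that the maxmin need not exist. This remains so when the players share all their information and the values converge uniformly. In that case the limit of the values may be close to $1$ while Eve, who knows everything that Adam knows, guarantees almost nothing.

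Table~\ref{tab:summary} lists these results together with the known ones. Our examples need a hidden component of the state that is drawn afresh infinitely often. They therefore do not decide Mertens' conjectures for games in which the state is observed and only a fixed parameter is hidden from Adam.

\begin{table}[htb]
\centering
{\footnotesize
\begin{tabular}{|l||c|c|c|}\hline
Class of games & Values converge & Maxmin exists & Eve guarantees the limit\\ \hline\hline
State and actions observed & Yes & Yes~\cite{MN81} & Yes~\cite{MN81}\\ \hline
One player & Yes~\cite{RSV02} & Yes~\cite{RSV02} & Yes~\cite{RSV02}\\ \hline
Recursive, Eve more informed & Yes~\cite{LV16} & Yes~\cite{LV16} & Yes~\cite{LV16}\\ \hline
Arbitrary signals & Not always~\cite{Zil16a} & Not always, Th.~\ref{thm:blind} & Not always\\ \hline
Public signals & Not always~\cite{Zil16a} & Not always, Th.~\ref{thm:public} & Not always\\ \hline
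Public signals, uniform convergence & Assumed & Not always, Th.~\ref{thm:public} & Not always, Th.~\ref{thm:public}\\ \hline
\end{tabular}}
\caption{Long-run behaviour of finite stochastic games with signals}
\label{tab:summary}
\end{table}

\end{document}
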